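\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{openproblem}{Open Problem}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{MSR Codes of Arbitrary Length Need Binomial Sub-packetization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A minimum storage regenerating (MSR) code spreads a file over $n$ nodes so that any $k$ nodes recover the file and any $d$ nodes rebuild a lost node with the least possible download. The number $\ell$ of field elements per node is called the sub-packetization. Put $s=d-k+1$. Li, Wang, Hu and Ye achieved $\ell=s^{\lceil n/(s+1)\rceil}$, which grows with $n$. The product-matrix codes and their generalization by Duursma and Wang have $\ell=\binom{k-1}{(k-1)/s}$ for every $n$, but their existence is established only for some parameters. The general lower bound of Alrabiah and Guruswami, about $e^{k/(2s)}$, is far from both values.

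We show that the binomial coefficient is asymptotically the right answer for long codes. Consider linear MSR codes in which a helper's message does not depend on the choice of the other helpers. For all sufficiently large $n$, and over every finite field, we prove
\[
\ell\ \ge\ \binom{k-1}{(k-1)/s}\exp\Big(-O\Big(\frac{k\ln^2 s}{s^2}\Big)\Big).
\]
When $k-1=ms$, we also construct codes of every length with $\ell=m\binom{k-1}{m}$. For large $s$ and $k/s$, the least sub-packetization of long codes is therefore $((e+o(1))s)^{k/s}$. This is exponentially more than suffices at length $d+1$. For fixed $m$, the lower bound is $(1-o(1))\binom{k-1}{m}$, so the Duursma--Wang codes are optimal including the leading constant. The proof shows that many repair subspaces must fail to span a node, and then applies algebraic shifting and the Kruskal--Katona theorem.
\end{abstract}

\section{Introduction}\label{sect:intro}

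An $(n,k,\ell)$ MDS array code over $\Fq$ is a linear code of dimension $k\ell$ with codewords $(C_0,\dots,C_{n-1})$, $C_j\in\Fq^\ell$, in which any $k$ of the nodes $C_j$ determine the rest. Suppose that one node fails and is rebuilt from $d$ helper nodes, where $k+1\le d\le n-1$. Dimakis \emph{et al.}~\cite{Dimakis10} showed that the helpers must send on average at least $\ell/s$ symbols each, where
\[
s=d-k+1 .
\]
MSR codes meet this bound for every failed node and every set of $d$ helpers. Their main cost is the sub-packetization $\ell$.

We use the following model throughout. An \emph{$(n,k,d,\ell)$ MSR code} is an $(n,k,\ell)$ MDS array code together with $(\ell/s)\times\ell$ matrices $R_{j,i}$, $j\ne i$, such that
\begin{equation}\label{eq:repair}
C_i\ \text{ is a linear function of }\ (R_{j,i}C_j: j\in\cH)
\end{equation}
for every node $i$ and every set $\cH$ of $d$ other nodes. Thus a helper needs to know only which node has failed. This property is known as helper-set independence~\cite{Balaji22}. It is automatic for $n=d+1$, and the codes in~\cite{Rashmi11,Duursma21,LWHY} have it. Helpers may send arbitrary linear combinations; optimal access is not required.

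\subsection{Previous results on the sub-packetization of MSR codes}

One line of constructions has sub-packetization exponential in the length. Wang, Tamo and Bruck~\cite{Wang16} obtained about $s^{k/(s+1)}$ for the repair of systematic nodes when $d=n-1$. Li, Wang, Hu and Ye~\cite{LWHY} obtained $s^{\lceil n/(s+1)\rceil}$ for all nodes and all $d$, over fields of linear size.

In a second line, $\ell$ depends only on $k$ and $d$. It starts with the product-matrix codes~\cite{Rashmi11}, which have $\ell=s$ for $d\ge 2k-2$. For $k-1=ms$, Duursma and Wang~\cite{Duursma21} proposed codes of arbitrary length with $\ell=\binom{k-1}{m}$. Their codes rely on the non-vanishing of a determinant, which they checked by computer for $\ell\le 10011$. Wang \emph{et al.}~\cite{WMLZLL} recently proved that these codes exist for $m=2,3$ and all $s$.

For optimal-access codes, tight lower bounds are known~\cite{Tamo14,Balaji22}. Without that restriction, Goparaju, Tamo and Calderbank~\cite{Goparaju14} proved a superpolynomial bound for fixed $s$, and Alrabiah and Guruswami~\cite{Alrabiah19} proved
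\begin{equation}\label{eq:AG}
\ell\ge \exp\Big(\frac{(k-1)(s-1)}{2s^2}\Big).
\end{equation}
Both results concern $n=d+1$ and extend to longer codes by puncturing, so they gain nothing from the additional nodes. The bounds of~\cite{ZLH} do depend on $n$, but they are bounds on the repair bandwidth over a fixed field. The following question from the survey~\cite{survey} was left open in~\cite{LWHY}.

\begin{openproblem}[{\cite[Open Problem 4]{survey}, paraphrased}]\label{op}
For given $(n,k,d)$, find MSR codes whose sub-packetization is as small as possible, with no restriction on access.
\end{openproblem}

Table~\ref{tab:cmp} compares the known bounds with ours.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
\multicolumn{3}{|c|}{Constructions}\\ \hline
Reference & Sub-packetization & Restrictions\\ \hline
\cite{LWHY} & $s^{\lceil n/(s+1)\rceil}$ & \\ \hline
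\cite{Rashmi11,Duursma21,WMLZLL} & $\binom{k-1}{m}$ & $m\le3$, or $\binom{k-1}{m}\le 10011$\\ \hline
Section~\ref{sect:upper} & $m\binom{k-1}{m}$ & large field\\ \hline
\multicolumn{3}{c}{}\\ \hline
\multicolumn{3}{|c|}{Lower bounds}\\ \hline
\cite{Alrabiah19} & $e^{m(s-1)/(2s)}$ & \\ \hline
Section~\ref{sect:lower} & $\binom{k-1}{m}\,e^{-O(m\ln^2 s/s)}$ & $n\ge n_0(k,d)$\\ \hline
\end{tabular}
\caption{Sub-packetization of MSR codes with $k-1=ms$, where $s=d-k+1$.}
\label{tab:cmp}
\end{table}

\subsection{Our contribution and key technique}

We answer Open Problem~\ref{op} asymptotically for long codes. Let $\ell^*(k,d)$ be the least $\ell$ such that, for every $n\ge d+1$, an $(n,k,d,\ell)$ MSR code exists over some finite field. The field may depend on $n$. Deleting nodes preserves~\eqref{eq:repair}. Hence there is a length $n_0(k,d)$ beyond which every MSR code, over every finite field, has $\ell\ge\ell^*(k,d)$.

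Define
\[
\theta=1-\frac1s,\qquad h_s=\frac{\ln s}{s}-\theta\ln\theta,\qquad \delta_s=\frac{2\ln s+3}{s-1}.
\]
The number $h_s$ is the binary entropy of $1/s$ in nats. Binomial coefficients with real arguments are defined through the Gamma function.

\begin{theorem}\label{thm:lower}
For all $k\ge3$ and $s\ge2$,
\[
\ell^*(k,d)\ \ge\ \binom{k-1}{(k-1)/s}\,\exp\big(-\delta_s h_s(k-1)\big).
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
For all $k\ge2$ and $s\ge 2$, we have $\ell^*(k,d)\le m\binom{ms}{m}$, where $m=\lceil (k-1)/s\rceil$.
\end{theorem}

\begin{corollary}\label{cor:main}
The following hold.
\begin{itemize}
\item[(i)] For fixed $s$ and $k\to\infty$,
\[
(1-\delta_s)h_s\le\liminf\frac{\ln\ell^*(k,d)}{k}\le\limsup\frac{\ln\ell^*(k,d)}{k}\le h_s .
\]
Hence all limit points of $\ell^*(k,d)^{s/k}$ are of the form $es\,(1-O(\ln^2 s/s))$.
\item[(ii)] If $k-1=ms$, $s\to\infty$ and $m=o(s/\ln^2 s)$, then
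\[
(1-o(1))\binom{k-1}{m}\le\ell^*(k,d)\le m\binom{k-1}{m}.
\]
For $m=2,3$ we have $\ell^*(k,d)=(1-o(1))\binom{k-1}{m}$.
\item[(iii)] For each fixed $s\ge64$, the lower limit in \textup{(i)} is larger than $(\ln s)/s$.
\end{itemize}
\end{corollary}

For long codes, part (i) raises the base in~\eqref{eq:AG} from at most $\sqrt e$ to $(e-o(1))s$, which is asymptotically sharp. Part (ii) shows that the Duursma--Wang codes are asymptotically optimal throughout this range, wherever they exist. Part (iii) shows that length has a price. The codes of~\cite{LWHY} have exponent $(\ln s)/(s+1)$ at $n=d+1$, and for $s\ge 64$ no construction can keep this exponent as $n$ grows.

The results have limits. For fixed $s$, the exponent is determined only up to the factor $1-\delta_s$, and Theorem~\ref{thm:lower} is trivial for $s\le8$. The threshold $n_0$ comes from a compactness argument and is not explicit. We do not settle the conjecture of~\cite{Alrabiah19} that $k\le(s+1)\log_s\ell+O(1)$ when $n=d+1$.

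We now outline the proof of Theorem~\ref{thm:lower}. Fix one helper node. For each failed node, the helper sends a subspace of dimension $\ell/s$ of its own contents. If codes of unbounded length exist, we may assume that these subspaces range over an irreducible variety. Generic members of the variety are then interchangeable. The proof has three steps.

First, we restrict to the subspace $U$ that a generic member meets in the largest fraction. Second, we count linear maps out of $U$, adapting the method of~\cite{Alrabiah19}. The count shows that, unless $\ell$ is already large, about $k$ generic members fail to span $U$. Third, we show that this failure forces $U$ to be large. Every non-spanning set of members is annihilated by some functional. By symmetry, a greedy basis of these functionals is indexed by shifted set families, and the Kruskal--Katona theorem bounds their size from below. Shifting a symmetric rank function in this way is an idea of Kalai~\cite{Kalai90}.

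Section~\ref{sect:prelim} fixes notation and states the preparatory lemmas. Section~\ref{sect:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sect:upper} proves Theorem~\ref{thm:upper} and Corollary~\ref{cor:main}.

\section{Preliminaries}\label{sect:prelim}

We write $[t]=\{1,\dots,t\}$ and $\kappa=k-1$, so that $d=\kappa+s$.

Let $V$ be a vector space of dimension $\ell$. Subspaces $H_1,\dots,H_\kappa\subseteq V$ of dimension $\ell/s$ form an \emph{MSR family} if, for each $i$, there are invertible linear maps $\Phi_{i,1}=\mathrm{id},\Phi_{i,2},\dots,\Phi_{i,s}$ of $V$ such that
\begin{equation}\label{eq:family}
V=\bigoplus_{a=1}^{s}\Phi_{i,a}(H_i),\qquad \Phi_{i,a}(H_j)=H_j\quad\text{for all } j\ne i \text{ and all } a.
\end{equation}
These conditions go back to~\cite{Tamo14}; see also~\cite{Goparaju14,Alrabiah19}. We need them for every choice of $\kappa$ failed nodes at once. The proof is in Appendix~\ref{app:family}.

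\begin{lemma}\label{lem:family}
In an $(n,k,d,\ell)$ MSR code, let $H_i$ be the row space of $R_{0,i}$ for $i\in[n-1]$. Then any $\kappa$ of $H_1,\dots,H_{n-1}$ form an MSR family.
\end{lemma}

Let $K$ be an algebraically closed field and $V=K^\ell$. Let $\Gr$ be the Grassmannian of subspaces of $V$ of dimension $\ell/s$, and write $H_x$ for the subspace given by a point $x\in\Gr$. Let $X\subseteq\Gr$ be closed and irreducible. A statement holds for \emph{generic} $x_1,\dots,x_t\in X$ if it holds on a nonempty open subset of $X^t$.

Since $X^t$ is irreducible, finitely many generic conditions can be met simultaneously. Consider a subspace built from $H_{x_1},\dots,H_{x_t}$ and fixed subspaces by sums, intersections and annihilators. Its dimension is a constructible function on $X^t$, so it has a generic value. This value does not change when the variables $x_1,\dots,x_t$ are permuted.

The next lemma is proved in Appendix~\ref{app:variety}.

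\begin{lemma}\label{lem:variety}
Let $k\ge3$, and suppose that $(n,k,d,\ell)$ MSR codes exist for all $n\ge d+1$. Then there are an algebraically closed field $K$ and a closed irreducible $X\subseteq\Gr$ such that $H_{x_1},\dots,H_{x_\kappa}$ is an MSR family for generic $x_1,\dots,x_\kappa\in X$.
\end{lemma}

For a family $\cD$ of $u$-element sets, the shadow $\partial\cD$ consists of the $(u-1)$-element sets contained in some member of $\cD$. We use Lov\'asz's form of the Kruskal--Katona theorem.

\begin{lemma}[{\cite[Problem 13.31]{Lovasz}}]\label{lem:KK}
If $u\ge1$ and $|\cD|=\binom yu$ for a real number $y\ge u$, then $|\partial\cD|\ge\binom{y}{u-1}$.
\end{lemma}

Finally, for real $x\ge0$ put
\[
B(x)=\binom{x}{x/s}=\frac{\Gamma(x+1)}{\Gamma(x/s+1)\,\Gamma(\theta x+1)} .
\]
The inequalities $\theta/s\le-\theta\ln\theta\le1/s$ give
\begin{equation}\label{eq:hs}
\ln s+\theta\le s\,h_s\le\ln s+1 .
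\end{equation}

\begin{lemma}\label{lem:B}
For $0\le x\le y$ we have $B(x)\le B(y)\le B(x)\,e^{(y-x)h_s}$. In particular, $B(y)\le e^{yh_s}$.
\end{lemma}

The proof is in Appendix~\ref{app:B}.

\section{Lower bound for long MSR codes}\label{sect:lower}

In this section $k\ge3$, $\ell=\ell^*(k,d)$, and $K$, $V$ and $X$ are given by Lemma~\ref{lem:variety}.

\subsection{A subspace of largest density}

For a subspace $U\subseteq V$, let $\gamma(U)$ be the generic value of $\dim(U\cap H_x)$. Fix a nonzero $U$ for which
\[
p=\gamma(U)/\dim U
\]
is as large as possible, as in the first step of a Harder--Narasimhan filtration. Comparing with $V$ gives $p\ge1/s$. Let $G_x\subseteq U^*$ be the annihilator of $U\cap H_x$.

\begin{lemma}\label{lem:stable}
For every subspace $W\subseteq U^*$, a generic $x\in X$ satisfies $\dim(W\cap G_x)\le\theta\dim W$.
\end{lemma}
\begin{proof}
Let $W$ be the annihilator of $U'\subseteq U$. Then $W\cap G_x$ is the annihilator of $U'+(U\cap H_x)$. For generic $x$, its dimension is
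\[
\dim U-\dim U'-\gamma(U)+\gamma(U').
\]
We have $\gamma(U)=p\dim U$ and $\gamma(U')\le p\dim U'$. So this dimension is at most $(1-p)\dim W\le\theta\dim W$.
\end{proof}

Let $\rho(z)$ be the generic dimension of $G_{x_1}\cap\dots\cap G_{x_z}$, with $\rho(0)=\dim U$. Equivalently, $\rho(z)$ is the generic codimension of $\sum_{j=1}^z (U\cap H_{x_j})$ in $U$. Define
\[
u=\max\{z: 0\le z\le\kappa,\ \rho(z)>0\}.
\]
We show that a small $u$ and a large $u$ each force $\ell$ to be large.

\subsection{Many repair subspaces fail to span}

\begin{lemma}\label{lem:count}
We have $\kappa-u\le 2\ln\ell+(e-1)\kappa/s$.
\end{lemma}
\begin{proof}
Choose $x_1,\dots,x_\kappa$ so that the subspaces $H_j=H_{x_j}$ form an MSR family and
\[
\dim\bigcap_{j\in Z}G_{x_j}=\rho(|Z|)\qquad\text{for all } Z\subseteq[\kappa].
\]
Put $U_j=U\cap H_j$. For disjoint $A,Z\subseteq[\kappa]$, let $\cM(A,Z)$ be the space of linear maps $f:U\to V$ with
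\[
f(U_j)\subseteq H_j\ \ (j\in A),\qquad f(U_j)=0\ \ (j\in Z).
\]
Let $i\notin A\cup Z$. The maps $\Phi_{i,a}$ preserve $H_j$ for all $j\in A$, so we obtain a linear map
\[
\cM(A\cup\{i\},Z)^s\longrightarrow\cM(A,Z),\qquad (f_1,\dots,f_s)\longmapsto\sum_{a=1}^s\Phi_{i,a}f_a .
\]
Let $(f_1,\dots,f_s)$ be in its kernel and let $v\in U_i$. Each $f_a(v)$ lies in $H_i$. The directness of the sum in~\eqref{eq:family} then gives $f_a(v)=0$ for all $a$. Hence every $f_a$ belongs to $\cM(A,Z\cup\{i\})$. Moreover, $f_1$ is determined by $f_2,\dots,f_s$. The kernel therefore has dimension at most $(s-1)\dim\cM(A,Z\cup\{i\})$, and
\begin{equation}\label{eq:step}
\dim\cM(A\cup\{i\},Z)\le\frac1s\dim\cM(A,Z)+\theta\dim\cM(A,Z\cup\{i\}).
\end{equation}

The inclusion of $U$ in $V$ is a nonzero element of $\cM([\kappa],\emptyset)$. Also, $\dim\cM(\emptyset,Z)=\ell\rho(|Z|)$. Applying~\eqref{eq:step} once for each $i\in[\kappa]$ gives
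\[
1\le\ell\sum_{Z\subseteq[\kappa]}\theta^{|Z|}s^{-(\kappa-|Z|)}\rho(|Z|)\le\ell^2\Pr[Y\ge\kappa-u],
\]
where $Y$ is binomial with parameters $\kappa$ and $1/s$. Since
\[
\mathbb E\,e^Y=\Big(1+\frac{e-1}{s}\Big)^\kappa\le e^{(e-1)\kappa/s},
\]
Markov's inequality yields $1\le\ell^2\exp\big(-(\kappa-u)+(e-1)\kappa/s\big)$.
\end{proof}

\subsection{Shifting: reduction from subspaces to set families}

This subsection uses Lemma~\ref{lem:stable} and the irreducibility of $X$, but not the maps $\Phi_{i,a}$.

\begin{lemma}\label{lem:shift}
We have $\dim U\ge\binom{u/\theta}{u}=B(u/\theta)$.
\end{lemma}
\begin{proof}
The case $u=0$ is trivial, so let $u\ge1$. For points $x_1,\dots,x_T\in X$ and a $u$-element set $F\subseteq[T]$, put
\[
G_F=\bigcap_{j\in F}G_{x_j}.
\]

\emph{Step 1: choice of the points.}
For $T\ge u$, let $w(T)$ be the generic dimension of the sum of all the $G_F$. The sequence $w(T)$ is nondecreasing and lies between $\rho(u)>0$ and $\dim U$. So we can fix $T>u$ with $w(T)=w(T-1)$, and we call this value $w$.

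For a family $\cF$ of $u$-element subsets of $[T]$, let $\rk(\cF)$ be the generic dimension of $\sum_{F\in\cF}G_F$. The function $\rk$ is invariant under permutations of $[T]$. Let $\Omega\subseteq X^T$ be a nonempty open set on which all these generic values are attained.

Choose $x_2,\dots,x_T$ so that $(x_1,x_2,\dots,x_T)\in\Omega$ for some $x_1$. The set of such $x_1$ is then nonempty and open. Put
\[
W=\sum_{F\not\ni1}G_F .
\]
This subspace has dimension $w(T-1)=w$ and does not depend on $x_1$. By Lemma~\ref{lem:stable}, we can choose $x_1$ so that the tuple lies in $\Omega$ and $\dim(W\cap G_{x_1})\le\theta w$.

Since $w(T)=w$, every $G_F$ is contained in $W$. If $1\in F$, then $G_F$ is also contained in $G_{x_1}$. Consequently
\begin{equation}\label{eq:star}
\rk(\{F:1\in F\})\le\theta w .
\end{equation}

\emph{Step 2: the greedy increments are shifted.}
Order the $u$-element subsets of $[T]$ lexicographically: $E<F$ if the least element of $E\triangle F$ lies in $E$. Define nonnegative integers
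\[
\omega(F)=\rk(\{E:E\le F\})-\rk(\{E:E<F\}).
\]
They sum to $w$. The sets containing $1$ form an initial segment of the order, so~\eqref{eq:star} becomes
\begin{equation}\label{eq:star2}
\sum_{F\ni1}\omega(F)\le\theta\sum_F\omega(F).
\end{equation}

Suppose that $i\notin F$ and $i+1\in F$. Let $\tau$ be the transposition of $i$ and $i+1$, and put $F'=\tau F$. We claim that
\begin{equation}\label{eq:mono}
\omega(F')\ge\omega(F).
\end{equation}
We first check that $E<F'$ implies $\tau E<F$. Let $j=\min(E\triangle F')$. Then $j\in E\setminus F'$, so $j\ne i$.
\begin{itemize}
\item If $j<i$ or $j>i+1$, then $j$ is also the least element of $\tau E\triangle F=\tau(E\triangle F')$, and $j\in\tau E$.
\item If $j=i+1$, then $E$ contains both $i$ and $i+1$, so $\tau E=E$. The sets $E$ and $F$ agree below $i$, and $i\in E\setminus F$.
\end{itemize}
In both cases $\tau E<F$.

By the symmetry of $\rk$, the number $\omega(F')$ is the dimension of $G_F$ modulo $\sum_{E<F'}G_{\tau E}$. This sum is contained in $\sum_{E<F}G_E$, which proves~\eqref{eq:mono}.

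Now let $1\notin F$ and $j\in F$. List the sets $F$ and $(F\setminus\{j\})\cup\{1\}$ in increasing order. The second list is entrywise at most the first. It can be reached from the first by repeatedly lowering by one the first entry in which the lists differ. Each such move is of the kind in~\eqref{eq:mono}. Hence
\begin{equation}\label{eq:mono2}
\omega\big((F\setminus\{j\})\cup\{1\}\big)\ge\omega(F).
\end{equation}

\emph{Step 3: a level set.}
For $a\ge1$, let $\cK_a=\{F:\omega(F)\ge a\}$. Each $F$ lies in exactly $\omega(F)$ of these families. By~\eqref{eq:star2}, some nonempty $\cK=\cK_a$ has at most $\theta|\cK|$ members containing $1$. Also $|\cK|\le w$. Put
\[
\cD=\{F\in\cK:1\notin F\},\qquad \cL=\{F\setminus\{1\}:1\in F\in\cK\}.
\]
Then $\cD$ is nonempty and $|\cL|\le\frac{\theta}{1-\theta}|\cD|$. By~\eqref{eq:mono2}, we have $\partial\cD\subseteq\cL$.

Write $|\cD|=\binom yu$ with $y\ge u$ real. Lemma~\ref{lem:KK} gives
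\[
|\cL|\ge\binom{y}{u-1}=\frac{u}{y-u+1}\,|\cD| .
\]
Comparing the two bounds on $|\cL|$, we get $y-u+1\ge u(1-\theta)/\theta$, that is, $y+1\ge u/\theta$. Therefore
\[
\dim U\ge w\ge|\cD|+|\cL|\ge\binom yu+\binom y{u-1}=\binom{y+1}{u}\ge\binom{u/\theta}{u}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

If $\ell>e^{\kappa h_s}$, then $\ell>B(\kappa)$ by Lemma~\ref{lem:B}, and we are done. Otherwise,~\eqref{eq:hs} gives $\ln\ell\le(\kappa/s)(\ln s+1)$. Lemma~\ref{lem:count} then yields
\[
\kappa-u\le\frac\kappa s\,(2\ln s+e+1)\le\frac\kappa s\,(2\ln s+4).
\]
Hence
\[
\frac u\theta\ge\kappa\,\frac{s-2\ln s-4}{s-1}=(1-\delta_s)\kappa .
\]
By Lemma~\ref{lem:shift}, $\ell\ge\dim U\ge B(u/\theta)$. If $u/\theta\ge\kappa$, this is at least $B(\kappa)$. If $u/\theta<\kappa$, Lemma~\ref{lem:B} gives
\[
B(u/\theta)\ge B(\kappa)\,e^{-(\kappa-u/\theta)h_s}\ge B(\kappa)\,e^{-\delta_sh_s\kappa}.
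\]
This proves the theorem. \qed

\subsection{A toy example}

Take $\kappa=2s$. Let $V=\Lambda^2K^{2s}$, and let $H_x=x\wedge K^{2s}$ for $x$ in the projective space of $K^{2s}$. Then $\ell=\binom{2s}{2}$ and $\dim H_x=2s-1=\ell/s$. The quotient of $V$ by $z$ generic members is $\Lambda^2K^{2s-z}$. It is nonzero exactly when $z\le 2s-2$. For $u=2s-2$ we have $u/\theta=2s$, so the bound in Lemma~\ref{lem:shift} equals $\ell$.

Compare this with $V=K^s\otimes K^s$ and the subspaces $\langle a\rangle\otimes K^s$ and $K^s\otimes\langle b\rangle$. This is the pattern of two groups of nodes in~\cite{Wang16,LWHY}. Taking $s-1$ members of each kind again gives $2s-2$ members that fail to span, yet the dimension is only $s^2$. Lemma~\ref{lem:shift} does not apply, because the members form two irreducible components and cannot be interchanged. A short code can balance its nodes between the components. A long code has many nodes in one of them.

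\section{MSR codes of arbitrary length with sub-packetization \texorpdfstring{$m\binom{ms}{m}$}{m binom(ms,m)}}\label{sect:upper}

Our construction is the exterior-algebra code of Duursma and Wang~\cite{Duursma21} with one change. They attach a vector of $\Fq^{m+1}$ to each node, whereas we attach an $m$-dimensional subspace of $\Fq^{m(m+1)}$. This costs a factor $m$ in the sub-packetization and makes the determinant condition easy to verify.

It suffices to treat $k=ms+1$. For smaller $k$, put $a=ms+1-k$ and start from an $(n+a,k+a,d+a,\ell)$ MSR code. Keep the codewords that vanish on the last $a$ nodes, and delete those nodes. The result is an $(n,k,d,\ell)$ MSR code, because the deleted nodes can serve as helpers whose messages are zero.

From now on $k=ms+1$ and $t=m+1$, so that $d=ts$.

\subsection{Construction}

Let $q\ge n$. Choose vectors $v_0,\dots,v_{n-1}$ in $E=\Fq^k$ such that any $k$ of them are independent. Let $A=\Fq^{tm}$. For subspaces $A_0,\dots,A_{n-1}\subseteq A$ of dimension $m$, define the following subspaces of $M=A\otimes\Lambda^tE$:
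\[
N_j=A_j\otimes(v_j\wedge\Lambda^mE),\qquad N_{j,i}=A_j\otimes(v_j\wedge v_i\wedge\Lambda^{m-1}E)\quad(i\ne j).
\]
Then $N_{j,i}\subseteq N_j$, and
\begin{equation}\label{eq:dims}
\dim N_j=m\binom{k-1}{m}=:\ell,\qquad \dim N_{j,i}=m\binom{k-2}{m-1}=\frac\ell s,\qquad \dim M=tm\binom kt=k\ell .
\end{equation}

\begin{lemma}\label{lem:choice}
For all sufficiently large $q$, the subspaces $A_j$ can be chosen so that:
\begin{itemize}
\item[(i)] any $t$ of them span $A$;
\item[(ii)] $\sum_{j\in\cH}N_{j,i}=A\otimes(v_i\wedge\Lambda^mE)$ for every $i$ and every set $\cH$ of $d$ indices different from $i$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:choice}. A file is a linear functional $\phi$ on $M$. Node $j$ stores the values of $\phi$ on a fixed basis of $N_j$.

\subsection{MDS property}

Let $J$ be a set of $k$ nodes. The vectors $v_j$, $j\in J$, form a basis of $E$. So the products $v_Y=\bigwedge_{j\in Y}v_j$, for $Y\subseteq J$ with $|Y|=t$, form a basis of $\Lambda^tE$. By Lemma~\ref{lem:choice}(i),
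\[
A\otimes v_Y=\sum_{j\in Y}A_j\otimes v_Y\subseteq\sum_{j\in J}N_j .
\]
Thus $\sum_{j\in J}N_j=M$, and the nodes in $J$ determine $\phi$. Since $\dim M=k\ell$, the code is MDS.

\subsection{Repair scheme}

When node $i$ fails, helper $j$ sends the values of $\phi$ on a fixed basis of $N_{j,i}$. By~\eqref{eq:dims}, these are $\ell/s$ linear combinations of its stored symbols, and they depend only on $i$ and $j$. By Lemma~\ref{lem:choice}(ii), any $d$ such messages determine $\phi$ on $A\otimes(v_i\wedge\Lambda^mE)$, which contains $N_i$. This proves Theorem~\ref{thm:upper}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) For fixed $s$, Stirling's formula gives $\ln B(x)=xh_s-O(\ln x)$ as $x\to\infty$. The inequalities now follow from Theorems~\ref{thm:lower} and~\ref{thm:upper}. The last assertion follows from~\eqref{eq:hs}.

(ii) By~\eqref{eq:hs}, $\delta_sh_s(k-1)\le m\delta_s(\ln s+1)=O(m\ln^2s/s)$. The two theorems give the displayed bounds. For $m=2,3$, the codes of~\cite{Duursma21,WMLZLL} satisfy~\eqref{eq:repair} and exist for every $n$ with $\ell=\binom{k-1}{m}$.

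(iii) By~\eqref{eq:hs},
\[
s(1-\delta_s)h_s\ge\ln s+\theta-\delta_s(\ln s+1).
\]
The function $\delta_s(\ln s+1)$ decreases for $s\ge64$ and is less than $0.93$ at $s=64$, whereas $\theta>0.98$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:family}}\label{app:family}

Let $T\subseteq[n-1]$ have size $\kappa$. Since $n-1\ge\kappa+s$, we can choose $P\subseteq[n-1]\setminus T$ of size $s$. The $k$ nodes in $T_0=T\cup\{0\}$ take arbitrary values and determine the codeword, so
\[
C_p=\sum_{j\in T_0}A_{p,j}C_j\qquad(p\in P)
\]
for some $\ell\times\ell$ matrices $A_{p,j}$. Each $A_{p,j}$ is invertible, because the nodes in $(T_0\setminus\{j\})\cup\{p\}$ determine $C_j$. Let $S_{j,i}$ be the row space of $R_{j,i}$. In particular, $H_i=S_{0,i}$.

Repair a node $i\in T$ from the $d$ nodes in $P\cup(T_0\setminus\{i\})$. By~\eqref{eq:repair}, there are $\ell\times(\ell/s)$ matrices $D_j$ with
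\[
C_i=\sum_jD_jR_{j,i}C_j .
\]
Let $D$ be the square matrix formed by placing the $D_p$, $p\in P$, side by side. For $j\in T_0$, let $Q_j$ be the square matrix formed by stacking the $R_{p,i}A_{p,j}$, $p\in P$. Comparing coefficients gives
\[
DQ_i=I,\qquad DQ_j=-D_jR_{j,i}\quad(j\in T_0\setminus\{i\}).
\]
The first identity shows that $Q_i$ is invertible. So every $S_{p,i}$ has dimension $\ell/s$, and
\begin{equation}\label{eq:full}
\bigoplus_{p\in P}S_{p,i}A_{p,i}=\Fq^{\ell}.
\end{equation}
The second identity gives $Q_j=-Q_iD_jR_{j,i}$, so $S_{p,i}A_{p,j}\subseteq S_{j,i}$. Comparing dimensions,
\begin{equation}\label{eq:align}
S_{p,i}A_{p,j}=S_{j,i}\qquad(i\in T,\ p\in P,\ j\in T_0\setminus\{i\}).
\end{equation}

Fix $p_1\in P$. For $i\in T$ and $p\in P$, let $\Phi_{i,p}$ be right multiplication of row vectors by
\[
A_{p,0}^{-1}A_{p,i}A_{p_1,i}^{-1}A_{p_1,0}.
\]
Then $\Phi_{i,p_1}$ is the identity. For $j\in T\setminus\{i\}$, equation~\eqref{eq:align} shows that the four factors act on $H_j$ as
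\[
H_j\longmapsto S_{p,j}\longmapsto S_{i,j}\longmapsto S_{p_1,j}\longmapsto H_j .
\]
Finally, $\Phi_{i,p}(H_i)=S_{p,i}A_{p,i}\,A_{p_1,i}^{-1}A_{p_1,0}$. By~\eqref{eq:full}, the direct sum of these subspaces over $p\in P$ is the whole space. This is~\eqref{eq:family}. \qed

\section{Proof of Lemma~\ref{lem:variety}}\label{app:variety}

Represent each subspace by a basis matrix. The statement that $\kappa$ such matrices give an MSR family is an existential first-order formula in the language of rings, and it remains true in field extensions.

Consider the theory of algebraically closed fields with constants for infinitely many basis matrices. Add axioms saying that any $\kappa$ of them, with distinct indices, give an MSR family. By Lemma~\ref{lem:family}, every finite part of this theory is satisfied in the algebraic closure of a finite field. By the compactness theorem, there are an algebraically closed field $K$ and subspaces $H_1,H_2,\ldots$ of $K^\ell$, any $\kappa$ of which form an MSR family.

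These subspaces are distinct. Indeed, since $\kappa\ge2$, any two of them, $H_i$ and $H_j$, lie in a common MSR family, in which $\Phi_{i,2}$ preserves $H_j$ but not $H_i$. So they form an infinite set $\Sigma\subseteq\Gr$.

The Zariski topology is Noetherian. Hence there is a closed set $X\subseteq\Gr$ that is minimal subject to $X\cap\Sigma$ being infinite. By minimality, $X$ is irreducible and every infinite subset of $X\cap\Sigma$ is dense in $X$. Split $X\cap\Sigma$ into disjoint infinite sets $\Sigma_1,\dots,\Sigma_\kappa$. Their product is dense in $X^\kappa$ and consists of MSR families.

By Chevalley's theorem, the MSR families form a constructible subset of $X^\kappa$. This subset is dense, so it contains a nonempty open set. \qed

\section{Proof of Lemma~\ref{lem:B}}\label{app:B}

Let $\psi=\Gamma'/\Gamma$. For $x>0$,
\[
(\ln B)'(x)=\psi(x+1)-\frac1s\,\psi(x/s+1)-\theta\,\psi(\theta x+1).
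\]
This is nonnegative, because $\psi$ is increasing and $1/s+\theta=1$.

The function $g(x)=\psi(x+1)-\ln x$ is decreasing, since
\[
\psi'(x+1)=\sum_{j\ge1}(x+j)^{-2}<\frac1x .
\]
Therefore
\[
(\ln B)'(x)=h_s+g(x)-\frac1s\,g(x/s)-\theta\,g(\theta x)\le h_s .
\]
Integrating the two bounds proves the first assertion. The second follows from $B(0)=1$. \qed

\section{Proof of Lemma~\ref{lem:choice}}\label{app:choice}

Write each $A_j$ as the column space of a $tm\times m$ matrix with variable entries. Each condition in (i) is the non-vanishing of a determinant, and this determinant is clearly a nonzero polynomial. These conditions also force $\dim A_j=m$.

Each condition in (ii) is likewise the non-vanishing of a determinant, because
\[
d\cdot\frac\ell s=t\ell=\dim\big(A\otimes(v_i\wedge\Lambda^mE)\big).
\]
The number and the degrees of all these polynomials do not depend on $q$. By the Schwartz--Zippel lemma, it suffices to show that each condition in (ii), taken alone, can be satisfied.

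Fix $i$ and $\cH$. Put $\bar E=E/\langle v_i\rangle$, which has dimension $ms$, and let $\bar v_j$ be the image of $v_j$. Under the isomorphism $v_i\wedge\Lambda^mE\cong\Lambda^m\bar E$, the condition becomes
\begin{equation}\label{eq:goal}
\sum_{j\in\cH}A_j\otimes(\bar v_j\wedge\Lambda^{m-1}\bar E)=A\otimes\Lambda^m\bar E .
\end{equation}

Partition $\cH$ into $t$ groups $\cH_1,\dots,\cH_t$ of size $s$. Write $A=L_1\oplus\dots\oplus L_t$ with $\dim L_g=m$. For each $g$, choose vectors $b_{g,j}\in L_g$, $j\in\cH\setminus\cH_g$, any $m$ of which are independent. This is possible because $q\ge n$. For $j\in\cH_h$, put
\[
A_j=\operatorname{span}\{b_{g,j}:g\ne h\}.
\]
This subspace has dimension $t-1=m$.

Fix $g$. The $ms$ vectors $\bar v_j$, $j\in\cH\setminus\cH_g$, form a basis of $\bar E$. For every $m$-element set $Y\subseteq\cH\setminus\cH_g$, the left side of~\eqref{eq:goal} contains $b_{g,j}\otimes\bar v_Y$ for all $j\in Y$. It therefore contains $L_g\otimes\bar v_Y$. The products $\bar v_Y$ span $\Lambda^m\bar E$, so the left side contains $L_g\otimes\Lambda^m\bar E$. Summing over $g$ proves~\eqref{eq:goal}. \qed

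\begin{thebibliography}{99}

\bibitem{Dimakis10}
A.~G. Dimakis, P.~B. Godfrey, Y.~Wu, M.~J. Wainwright, and K.~Ramchandran, ``Network coding for distributed storage systems,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~9, pp.~4539--4551, 2010.

\bibitem{Balaji22}
S.~B. Balaji, M.~Vajha, and P.~V. Kumar, ``Lower bounds on the sub-packetization level of MSR codes and characterizing optimal-access MSR codes achieving the bound,'' \emph{IEEE Trans. Inf. Theory}, vol.~68, no.~10, pp.~6452--6471, 2022.

\bibitem{Rashmi11}
K.~V. Rashmi, N.~B. Shah, and P.~V. Kumar, ``Optimal exact-regenerating codes for distributed storage at the MSR and MBR points via a product-matrix construction,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~8, pp.~5227--5239, 2011.

\bibitem{Duursma21}
I.~Duursma and H.-P. Wang, ``Multilinear algebra for minimum storage regenerating codes: a generalization of the product-matrix construction,'' \emph{Appl. Algebra Engrg. Comm. Comput.}, 2021.

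\bibitem{LWHY}
G.~Li, N.~Wang, S.~Hu, and M.~Ye, ``MSR codes with linear field size and smallest sub-packetization for any number of helper nodes,'' arXiv:2303.10467, 2023.

\bibitem{Wang16}
Z.~Wang, I.~Tamo, and J.~Bruck, ``Explicit minimum storage regenerating codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~62, no.~8, pp.~4466--4480, 2016.

\bibitem{WMLZLL}
K.~Wang, W.~Ma, Z.~Li, Y.~Zhang, X.~Li, and G.~Luo, ``MSR codes with polynomial subpacketization via symmetric algebra and multivariate interpolation,'' arXiv:2611.37207, 2026.

\bibitem{Tamo14}
I.~Tamo, Z.~Wang, and J.~Bruck, ``Access versus bandwidth in codes for storage,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~4, pp.~2028--2037, 2014.

\bibitem{Goparaju14}
S.~Goparaju, I.~Tamo, and R.~Calderbank, ``An improved sub-packetization bound for minimum storage regenerating codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~60, no.~5, pp.~2770--2779, 2014.

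\bibitem{Alrabiah19}
O.~Alrabiah and V.~Guruswami, ``An exponential lower bound on the sub-packetization of minimum storage regenerating codes,'' arXiv:1901.05112; conference version in \emph{Proc. 51st ACM STOC}, pp.~979--985, 2019.

\bibitem{ZLH}
Z.~Zhang, G.~Li, and S.~Hu, ``From linear exact repair to mixed-alphabet codes: the bandwidth-subpacketization tradeoff of MDS array codes,'' arXiv:2610.29144, 2026.

\bibitem{survey}
V.~Ramkumar, S.~B. Balaji, B.~Sasidharan, M.~Vajha, M.~N. Krishnan, and P.~V. Kumar, ``Codes for distributed storage,'' \emph{Found. Trends Commun. Inf. Theory}, vol.~19, no.~4, pp.~547--813, 2022.

\bibitem{Kalai90}
G.~Kalai, ``Symmetric matroids,'' \emph{J. Combin. Theory Ser. B}, vol.~50, no.~1, pp.~54--64, 1990.

\bibitem{Lovasz}
L.~Lov\'asz, \emph{Combinatorial Problems and Exercises}. North-Holland, 1979.

\end{thebibliography}

\end{document}
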